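\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theomain}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TN}{\mathcal T_N}
\newcommand{\NN}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\eps}{\varepsilon}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}
\title[The Gibbs flow of the half-wave equation]{Existence and uniqueness of the Gibbs flow for the 1D cubic periodic half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Wick ordered defocusing cubic half-wave equation on the circle has a unique global flow preserving its Gibbs measure, and that this flow is the limit of the Galerkin approximations. The data lie below $L^2$, where only weak solutions obtained by compactness were known.
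\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem for the Wick ordered half-wave equation
\begin{equation}\label{HW}
\begin{cases}
(\im\partial_t-|D_x|)u=\,:\!|u|^2u\!:\,,\qquad (t,x)\in\R\times\T,\quad \T=\R/(2\pi\Z),\\
u(0,x)=f(x),
\end{cases}
\end{equation}
with data distributed according to the Gibbs measure.

The cubic half-wave equation is globally well-posed in $H^{1/2}$ \cite{GG2}. Georgiev, Tzvetkov and Visciglia \cite{GTV} showed that its solution map is not uniformly continuous on bounded sets of $H^s$ for $1/4<s<1/2$, and asked whether a continuous flow exists below the energy space; see also \cite{CP}. We study the statistical form of this question, at a regularity below the scaling critical space $L^2$.

We begin with the definitions. Integrals over $\T$ are normalized, $\langle n\rangle=1+|n|$ and $\|f\|_{H^s}^2=\sum\langle n\rangle^{2s}|\hat f(n)|^2$. Let $\mu$ be the law of
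$$\sum_{n\in\Z}\langle n\rangle^{-1/2}g_n\,e^{\im nx},$$
where the $g_n$ are independent standard complex Gaussians. It is carried by $X^0=\bigcap_{s>0}H^{-s}$, and $\mu(L^2)=0$. A \emph{cutoff} is a finitely supported Fourier multiplier $m:\Z\to[-1,1]$. With $\sigma_m=\sum m(n)^2\langle n\rangle^{-1}$, set
$$V_m(f)=\frac12\int\big(|mf|^4-4\sigma_m|mf|^2+2\sigma_m^2\big),\qquad \NN_m(f)=m\big((|mf|^2-2\sigma_m)mf\big).$$
The equation
\begin{equation}\label{HWm}
(\im\partial_t-|D_x|)u=\NN_m(u)
\end{equation}
has a global flow $\Phi^m_t$. By Liouville's theorem and the conservation of mass and energy, it preserves the probability measure $\rho_m$ proportional to $e^{-V_m}\mu$. When $m$ is the projection $P_N$ on the frequencies $|n|\le N$, we use the index $N$ in place of $m$. In this case the constant $\sigma_N$ only multiplies $P_Nu$ by a phase.

As $N=2^k\to\infty$, $V_N$ and $\NN_N$ converge $\mu$-almost everywhere to limits $V$ and $\NN$. By definition $:\!|u|^2u\!:\,=\NN(u)$, and the Gibbs measure $\rho$ is the probability measure proportional to $e^{-V}\mu$. It is equivalent to $\mu$. We regard these limits as the case $m\equiv1$.

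A random variable $u$ with values in $C([0,T];X^0)$ is an \emph{admissible solution} of \eqref{HWm} if, for some constant $C_0$,
\begin{equation}\label{adm}
\PP(u(t)\in A)\le C_0\,\rho_m(A)\qquad\text{for all $t$ and all Borel sets $A$},
\end{equation}
and almost surely $u(t)=u(0)-\im\int_0^t(|D_x|u+\NN_m(u))\,d\tau$ in $H^{-2}$. Condition \eqref{adm} ensures that the nonlinearity is defined. It is the bounded compression condition of the DiPerna--Lions theory \cite{DL,AF}.

\begin{theomain}\label{main}
There is a measurable map $f\mapsto(\Phi_tf)_{t\in\R}\in C(\R;X^0)$, defined $\rho$-almost everywhere, with the following properties.
\begin{enumerate}[label=\alph*)]
\item The function $\Phi_tf$ solves \eqref{HW}. Each $\Phi_t$ preserves $\rho$, and for all $t,t'$ one has $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere.
\item Every admissible solution $u$ of \eqref{HW} satisfies, almost surely, $u(t)=\Phi_tu(0)$ for all $t$.
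\item For all $T,s>0$ there are $\gamma,C>0$ such that for $N\ge2$
$$\rho\Big\{f:\ \sup_{|t|\le T}\|\Phi_tf-\Phi^N_tf\|_{H^{-s}}>N^{-\gamma}\Big\}\le C(\log N)^{-2}.$$
In particular $\Phi^Nf\to\Phi f$ almost surely along $N=2^k$. For any sequence of cutoffs $m_k\to1$ pointwise, $\Phi^{m_k}f\to\Phi f$ in probability in $C([-T,T];H^{-s})$.
\end{enumerate}
\end{theomain}

Burq, Thomann and Tzvetkov \cite{BTT} constructed a Gibbs measure for the half-wave equation and, by compactness, global weak solutions with an invariant law. (They renormalize with the mass in place of $\sigma_N$, which changes the truncated solutions by a phase, and they point out the present variant.) They described the problem as out of reach of the methods for strong solutions and left uniqueness open. Theorem \ref{main} shows that the evolution is determined by the initial datum and does not depend on the cutoff. It makes no claim about paths outside the class \eqref{adm}, nor about approximations in which only the data are regularized.

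For the dispersion $|D_x|^\alpha$, strong Gibbs dynamics were obtained by Sun and Tzvetkov \cite{ST1,ST2}, and then for all $\alpha>1$ by Liang and Wang \cite{LW}. For other results on invariant Gibbs measures we refer to \cite{B,De,DNY,WYZZ}. The local theory in these works uses a smoothing effect due to dispersion. At $\alpha=1$ all interactions between waves travelling in the same direction are resonant, and the second Picard iterate gains no regularity \cite{LW,Oh}. The resonant part of the equation is the Szeg\H{o} equation, whose flow extends to $\BMO$ and to $L^2$ by complete integrability \cite{GK,GP}. No Lax pair is known for \eqref{HW}, and our data belong to neither space.

Our proof rests on a bound for the linearization of $\Phi^N_t$. Since $\|P_Nu\|_{L^\infty}$ is of order $\log N$, Gronwall's lemma only gives $\exp(Ct\log^2N)$. This is too large for a logarithmic argument such as that of Bourgain and Bulut \cite{BB}. We obtain $N^\eps$ on a time interval independent of $N$. The reason is that large values of $|u|$ cannot persist along a characteristic: we construct a function $\beta$, small in $\BMO$, which decreases along characteristics at the rate $|u|^2-O(\log N)$. A power of $e^{\beta}$ is then both a Muckenhoupt weight and a ghost weight in the sense of Alinhac \cite{Al}.

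The function $\beta$ comes from the Lax pair of G\'erard and Grellier \cite{GG1}, written as a Riemann--Hilbert problem. This structure is broken by the waves travelling in the opposite direction and by the truncation. The first error oscillates in time. For the second we use Gaussian concentration when the spectral parameter is imaginary, and then analytic continuation.

The linear bound alone does not compare two truncations, because their vector fields are not close in $L^2$. Their Hamiltonians, however, differ by $N^{-1/2+\eps}$ in probability. We use the symplectic structure to turn this into closeness of the low frequencies of the two flows. This step is a finite difference version of the integration by parts behind the classical KMS condition (see \cite{AS}).

Section \ref{sRH} treats the Riemann--Hilbert problem. In Section \ref{sred} we reduce Theorem \ref{main} to the linear bound, which is proved in Sections \ref{sest} and \ref{spro}.

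\section{A Riemann--Hilbert problem for the Szeg\H{o} equation}\label{sRH}
We write $P_I$, $P_{>0}$, $P_{<0}$, $P_{\le0}$ for the projections on the indicated frequencies, $\TN$ for the range of $P_N$, and
$$J=\log N.$$
A function on $\T$ is called holomorphic (antiholomorphic) if its frequencies are nonnegative (nonpositive). We use the standard theory of $\BMO$ from \cite[Chapter VI]{Ga}. Let
$$e_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad e_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad e_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
Given a smooth function $y$ and $\kappa\in\C$, we look for a matrix function $\Psi=\Psi[y]$ with
\begin{equation}\label{RH}
\Psi=\Id+\kappa e_+P_{>0}(y\Psi)+\kappa e_-P_{<0}(\bar y\Psi).
\end{equation}
This problem is classical in the theory of Hankel operators and of the nonlinear Fourier transform \cite{AAK,TT}. It is equivalent to $\int\Psi=\Id$ together with
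\begin{equation}\label{Gpm}
G_-=(\Id-\kappa ye_+)\Psi\ \text{ antiholomorphic},\qquad G_+=(\Id-\kappa\bar ye_-)\Psi\ \text{ holomorphic}.
\end{equation}
The first row of $\Psi$ is holomorphic and the second is antiholomorphic. Hence only $P_{>0}y$ matters, and $\Psi$ has degree at most $N$ if $y\in\TN$. By \eqref{Gpm}, $\det\Psi=\det G_\pm$ is constant.

\begin{lemma}\label{lRH}
Fix $2\le p<\infty$. Let $y\in\TN$ and assume that $\delta=|\kappa|\,\|y\|_{\BMO}$ is small, depending on $p$. Then \eqref{RH} has a unique solution, analytic in $\kappa$ and smooth in $y$, and
\begin{equation}\label{Psib}
\|\Psi^{\pm1}-\Id\|_{L^p}\lesssim\delta,\qquad |\Psi(x)\Psi(x')^{-1}|\lesssim(1+N|x-x'|)^{2/p}.
\end{equation}
If $\kappa$ is real, then $\Psi=\left(\begin{smallmatrix}a&b\\ \bar b&\bar a\end{smallmatrix}\right)$ with $|b|<|a|$ in the closed unit disc, and the branch of $\arg a$ with mean zero satisfies
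\begin{equation}\label{arg}
\|\arg a\|_{\BMO}\lesssim\delta,\qquad\|\arg a\|_{L^\infty}\lesssim1+\delta J.
\end{equation}
\end{lemma}
\begin{proof}
For antiholomorphic $f$ we have $P_{>0}(yf)=[P_{>0},y]f$, and this commutator has norm $O(\|y\|_{\BMO})$ on $L^p$ \cite{CRW}. The term with $\bar y$ is similar. Thus, for any smooth $y$ with $\delta$ small, \eqref{RH} is solved by a Neumann series. We get $\|\Psi-\Id\|_{L^p}\lesssim\delta$ and $\det\Psi=1+O(\delta)$, hence the first estimate.

We localize it by conformal invariance. Let $\varphi$ be an automorphism of the disc with $\varphi(0)=z$. Then $\|y\circ\varphi\|_{\BMO}\lesssim\|y\|_{\BMO}$, and $\Psi\circ\varphi$ satisfies \eqref{Gpm} with $y\circ\varphi$ in place of $y$. By uniqueness $\Psi\circ\varphi=\Psi[y\circ\varphi]\,C_z$, where $C_z=\int\Psi\circ\varphi$ is the harmonic extension of $\Psi$ at $z$. If $\mathcal P_z$ is the Poisson kernel, this gives
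\begin{equation}\label{loc}
\Psi=\Psi_zC_z,\qquad\int|\Psi_z^{\pm1}-\Id|^p\,\mathcal P_z\lesssim\delta^p,\qquad\det C_z=1+O(\delta).
\end{equation}
Every $f\in\TN$ satisfies $|f(x)|^p\lesssim\int N(1+N|x-\cdot|)^{-2}|f|^p$. Choose $z$ with $\arg z=x$ and $1-|z|\sim N^{-1}+|x-x'|$. Since $\Psi_z^{\pm1}$ have degree at most $N$, their size at $x$ and at $x'$ is $O((1+N|x-x'|)^{1/p})$. This proves \eqref{Psib}.

For real $\kappa$ the form of $\Psi$ follows from uniqueness, and $|a(z)|^2-|b(z)|^2=\det C_z\ge1/2$. The upper left entries of $\Psi=\Psi_zC_z$ and of $C_z=\Psi_z^{-1}\Psi$ give
$$\big|\log|a|-\log|a(z)|\big|\le\Big|\frac a{a(z)}-1\Big|+\Big|\frac{a(z)}a-1\Big|\lesssim|\Psi_z-\Id|+|\Psi_z^{-1}-\Id|.$$
By \eqref{loc}, $\log|a|$ is $O(\delta)$ in $\BMO$, and so is its conjugate function $\arg a$. The averages of $\arg a$ on arcs of length $N^{-2}$ are therefore $O(\delta J)$. As $|\partial_x\arg a|\lesssim N^2$, we obtain \eqref{arg}.
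\end{proof}

Next we compute the derivative of $\Psi$ in a direction $h$. The matrices
$$E=\Psi^{-1}e_+\Psi=G_-^{-1}e_+G_-,\qquad F=\Psi^{-1}e_-\Psi=G_+^{-1}e_-G_+$$
are antiholomorphic and holomorphic respectively. Set $\Xi[h]=\Psi^{-1}d\Psi[h]$. Then $\Xi[h]-\kappa hE=G_-^{-1}dG_-[h]$ is antiholomorphic. The second row of its mean vanishes, because the second row of $\int G_-$ is always $(0,1)$. Arguing in the same way with $G_+$, we find
\begin{equation}\label{Xi}
\Xi[h]=\kappa P_{>0}(hE)+\kappa P_{<0}(\bar hF)+\kappa\int\big(h\,e_-e_+E+\bar h\,e_+e_-F\big).
\end{equation}

\begin{lemma}\label{lunit}
If $\kappa\in\im\R$, then \eqref{RH} has a unique solution for every $y\in\TN$. It is smooth in $y$, and it is a positive constant times an $SU(2)$-valued function. For $h\in\TN$,
\begin{equation}\label{XiH}
\|\Xi[h]\|_{H^{1/2}}\lesssim|\kappa|\,\|h\|_{H^{1/2}}.
\end{equation}
Moreover $\Psi[y+h]$ is a constant multiple of $\Psi[y]g$, where $g$ is $SU(2)$-valued and $\|g\|_{H^{1/2}}\lesssim1+|\kappa|\,\|h\|_{H^{1/2}}$.
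\end{lemma}
\begin{proof}
The operator $(f_1,f_2)\mapsto(P_{>0}(yf_2),P_{<0}(\bar yf_1))$ is self-adjoint on pairs with frequencies in $[1,N]$ and $[-N,-1]$. This gives existence, uniqueness and smoothness. By uniqueness $\Psi=\left(\begin{smallmatrix}a&b\\ -\bar b&\bar a\end{smallmatrix}\right)$, and $\det\Psi=\int(|a|^2+|b|^2)\ge1$. In particular $|E|=|F|=1$ and $F=E^\dagger$, the adjoint matrix. Since $E$ is antiholomorphic,
$$\|P_{\ge j}(hE)\|_{L^2}=\|P_{\ge j}(E\,P_{\ge j}h)\|_{L^2}\le\|P_{\ge j}h\|_{L^2}.$$
Summing the squares over $j\ge1$, and treating $\bar hF$ likewise, gives \eqref{XiH}.

Let $g_\tau$ be $\Psi[y]^{-1}\Psi[y+\tau h]$, normalized to lie in $SU(2)$. Then $\partial_\tau g_\tau=g_\tau\Xi_\tau$, where $\Xi_\tau$ is the traceless part of $\Xi[h]$ at $y+\tau h$. By unitarity, $|g_1(x)-g_1(x')|\le\int_0^1|\Xi_\tau(x)-\Xi_\tau(x')|\,d\tau$. We conclude because the square of the $H^{1/2}$ seminorm of $g$ is comparable to $\iint|g(x)-g(x')|^2|x-x'|^{-2}$.
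\end{proof}

The link with the Szeg\H{o} equation is the following identity.
\begin{lemma}\label{lLax}
Let $\kappa=1/\lambda>0$ be as in Lemma \ref{lRH}, let $\varpi\in\R$ and $\alpha=(\lambda^2+\varpi)/2$. Set
$$h_0=-\im(|y|^2+\varpi)y,\qquad \ell=P_{\le0}y,\qquad\mathcal M=-\im\begin{pmatrix}|y|^2+\alpha&-\lambda y\\ \lambda\bar y&-|y|^2-\alpha\end{pmatrix}.$$
Then
$$P_{>0}\big(\Xi[h_0]-\Psi^{-1}\mathcal M\Psi\big)=\im\lambda P_{>0}\big(\bar\ell\,G_-^{-1}e_-G_-\big).$$
\end{lemma}
\begin{proof}
Multiplying the matrices, one finds
$$(\Id-\kappa ye_+)(\kappa h_0e_+-\mathcal M)(\Id+\kappa ye_+)=\im(\alpha e_0+\lambda\bar ye_-).$$
Hence $\kappa h_0E-\Psi^{-1}\mathcal M\Psi=\im G_-^{-1}(\alpha e_0+\lambda\bar ye_-)G_-$. Since $G_-^{\pm1}$ and $\bar y-\bar\ell$ are antiholomorphic, the claim follows from \eqref{Xi}.
\end{proof}

\section{A reduction of the problem}\label{sred}
Throughout, $N$ is large and
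$$\eps=10^{-3},\qquad M=J^{100},\qquad|f|_\flat=\max\big\{\|P_If\|_{L^\infty}:\ I\subset[-M^{10},M^{10}]\text{ an interval}\big\}.$$
Let $U(t)\in\TN$ be a trajectory of $\Phi^N$. We shall use that
\begin{equation}\label{crude}
\|\partial_tU\|_{L^\infty}\le N^2\quad\text{as long as}\quad\|U\|_{L^\infty}\le N^{1/10}.
\end{equation}
Let $S_U(t,t')$ be the propagator on $\TN$ of the linearized equation
\begin{equation}\label{lin}
(\im\partial_t-|D_x|)w=P_N\mathcal Lw,\qquad\mathcal Lw=2(|U|^2-\sigma_N)w+U^2\bar w.
\end{equation}
It preserves the symplectic form $\operatorname{Im}\int w_1\bar w_2$. We say that $U$ is \emph{$A$-stable} on an interval $I$ if
$$\|U(t)\|_{L^\infty}\le A,\qquad\|S_U(t,t')\|_{L^4\to L^4}\le A\qquad\text{for all }t,t'\in I.$$
In this section we deduce Theorem \ref{main} from the next statement.

\begin{proposition}\label{key}
There are $t_0\in(0,1/2)$ and, for large $N$, sets $\Sigma_N\subset\TN$ with $\rho_N(P_Nf\notin\Sigma_N)\le N^{-20}$ and the following property. If $f\in\Sigma_N$ and $|\Phi^N_tf|_\flat\le J^{1/10}$ on an interval $I\subset[-t_0,t_0]$, then $\Phi^N_tf$ is $N^\eps$-stable on $I$.
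\end{proposition}

We recall some standard facts on Wick powers (see \cite{Si,BTT}); they are uniform in $m$. The $n$-th Fourier coefficient of a Wick monomial of degree $d$ in $mf,\overline{mf}$ has its second moment bounded by the $d$-fold convolution of $\langle n\rangle^{-1}$, which is $O(\langle n\rangle^{-1}\log^{d-1}(2+|n|))$. The terms that involve a frequency larger than $N\ge2|n|$ contribute $O(J^{d-2}/N)$. Polynomials $Q$ of degree $d$ in the $g_n,\bar g_n$ satisfy $\|Q\|_{L^q(\mu)}\le q^{d/2}\|Q\|_{L^2(\mu)}$ for $q\ge2$. Together with Nelson's argument, this gives for every $q<\infty$ and $s>0$
\begin{equation}\label{wick}
\|V-V_N\|_{L^q(\mu)}\lesssim JN^{-1/2},\qquad\|e^{-V_m}\|_{L^q(\mu)}\sim1,\qquad\|\NN_m\|_{L^q(\mu;H^{-s})}\lesssim1.
\end{equation}
In particular $\rho_m(A)\lesssim\mu(A)^{1/2}$. If $m_k\to1$ pointwise, then $V_{m_k}\to V$ and $\NN_{m_k}\to\NN$ in these norms, and $\rho_{m_k}\to\rho$ in total variation. Finally
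$$\Upsilon_m(f)=1+\sum_{1\le j+k\le3}\big\|P_{3N}:\!(mf)^j(\overline{mf})^k\!:\big\|_{L^\infty}$$
is $O(N^\eps)$ in every $L^q(\mu)$. We have $\|P_N\NN_m(f)\|_{L^2}\le\Upsilon_m(f)$, and the binomial formula for Wick powers shows that, for almost every $f$ and all $h\in\TN$,
\begin{equation}\label{binom}
\Big|V_m(f+h)-V_m(f)-2\operatorname{Re}\int\NN_m(f)\bar h\Big|\lesssim\Upsilon_m(f)\,\|h\|_{L^2}^2\big(1+N\|h\|_{L^2}^2\big).
\end{equation}

\begin{lemma}\label{lpert}
Let $U$ be $A$-stable on $I$, with $A\le2N^\eps$ and $|I|\le1$. Let $U'$ be another trajectory in $\TN$, and suppose that $w=U'-U$ satisfies $\|w(t')\|_{L^4}\le r\le N^{-1/3}$ for some $t'\in I$. Then $U'$ is $2A$-stable on $I$, and for $t\in I$
$$\|w(t)\|_{L^4}\le2Ar,\qquad\|w(t)-S_U(t,t')w(t')\|_{L^4}\lesssim A^4N^{1/4}r^2.$$
\end{lemma}
\begin{proof}
The function $w$ solves \eqref{lin} with the source $P_N(2U|w|^2+\bar Uw^2+|w|^2w)$. As long as $\|w\|_{L^4}\le2Ar$, Bernstein's inequality gives $\|w\|_{L^\infty}\lesssim N^{1/4}Ar\ll1$, and Duhamel's formula gives the second estimate. Its right-hand side is $o(r)$, so both estimates hold on $I$. The linearized operators at $U$ and $U'$ differ by $O(A^2N^{1/4}r)=o(1/A)$ on $L^4$. Hence $U'$ is $2A$-stable.
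\end{proof}

Set $d_N(f,g)=\max_{|n|\le N^{1/4}}|\hat f(n)-\hat g(n)|$. In the next lemma the measure $\PP$ may have total mass less than one.

\begin{lemma}\label{lcomp}
Let $m$ be a cutoff or $m\equiv1$, and assume
\begin{equation}\label{close}
\|V_m-V_N\|_{L^2(\mu)}\le N^{-1/2+\eps}.
\end{equation}
Let $u$ be an admissible solution of \eqref{HWm} on $[0,T]$, $T\le t_0$. Outside an event of probability $O(C_0J^{-2})$, the trajectory $\Phi^N_tP_Nu(0)$ is $2N^\eps$-stable on $[0,T]$ and
$$\sup_{0\le t\le T}d_N\big(u(t),\Phi^N_tu(0)\big)\le N^{-1/10}.$$
\end{lemma}
\begin{proof}
Put $W=V_m-V_N$, $\Upsilon=\Upsilon_m+\Upsilon_N$ and $\delta=N^{-3/8}$. By \eqref{close}, $W$ is $O(N^{-1/2+\eps})$ in every $L^q(\mu)$. On the set $\{|W|\le1\}$ we have $\rho_m\lesssim\rho_N$. Let $\psi$ range over the functions $e^{\im nx}$, $\im e^{\im nx}$ with $|n|\le N^{1/4}$, and define
\begin{gather*}
\Theta_{r,\psi}f=\Phi^N_{-r}\big(\Phi^N_rf+\delta\psi\big),\qquad\mathcal O_r=\big\{f:\ |W(f)|\le1,\ \|P_N\Phi_r^Nf\|_{L^\infty}\le2N^\eps\big\},\\
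Q_{r,\psi}=\delta^{-1}\big(|W|+\mathbf 1_{\mathcal O_r}|W\circ\Theta_{r,\psi}|\big)+N^{4\eps}\Upsilon\big(\delta N^{1/4}+|W|\big).
\end{gather*}
If $\|P_Ng\|_{L^\infty}\le2N^\eps$, the translation by $\delta\psi$ changes $\|P_Ng\|^2_{H^{1/2}}+V_N(g)$ by $o(1)$. Using the invariance of $\rho_N$ before and after this translation, we get
$$\int_{\mathcal O_r}|W\circ\Theta_{r,\psi}|^q\,d\rho_m\lesssim\int|W|^q\,d\rho_N.$$
Consequently $\|Q_{r,\psi}\|_{L^q(\rho_m)}\lesssim N^{-1/8+5\eps}$ for every $q$.

Consider the grid $\tau_j=jT/N^6$. Outside an event of probability $O(C_0J^{-2})$:
\begin{enumerate}[noitemsep,label=(\roman*)]
\item $P_Nu(\tau_j)\in\Sigma_N$ for all $j$;
\item $\int_0^tQ_{t-\tau,\psi}(u(\tau))\,d\tau\le N^{-1/9}$ for all $\psi$ and all grid points $t$;
\item $\|\partial_tP_Nu\|_{L^2([0,T];L^\infty)}\le N^2$, so that $P_Nu$ moves by at most $1/N$ in one step;
\item $|u(t)|_\flat\le\frac12J^{1/10}$ for all $t$.
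\end{enumerate}
Indeed (i) follows from \eqref{adm} and a union bound, and (ii), (iii) from Markov's inequality with a large exponent. For (iv), the Gaussians $P_If(x)$ that define $|f|_\flat$ have variance $O(\log J)$, so that $\mu(|f|_\flat>\frac14J^{1/10})\le\exp(-J^{1/6})$. We use this on a time grid of mesh $M^{-60}$, together with the analogue of (iii) at frequency $M^{10}$.

Assume (i)--(iv) and set $U_\tau(t)=\Phi^N_{t-\tau}P_Nu(\tau)$. We prove by downward induction on $j$ that
\begin{equation}\label{Hj}
U_\tau\text{ is $2N^\eps$-stable on $[\tau,T]$ for every }\tau\in[\tau_j,T].
\end{equation}
For $\tau_j=T$ this follows from Proposition \ref{key} with $I=\{0\}$. Assume \eqref{Hj}, let $\tau_j\le\tau\le t$, and write $f=u(\tau)$, $\xi=S_{U_\tau}(\tau,t)\psi$. For almost every $\tau$ we have $\partial_\tau U_\tau(t)=S_{U_\tau}(t,\tau)\big[-\im P_N(\NN_m-\NN_N)(f)\big]$. As the propagator is symplectic,
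\begin{equation}\label{sympl}
\partial_\tau\operatorname{Im}\int U_\tau(t)\bar\psi=-\operatorname{Re}\int(\NN_m-\NN_N)(f)\,\bar\xi.
\end{equation}
By Lemma \ref{lpert}, the function $h=\Theta_{t-\tau,\psi}f-f\in\TN$ satisfies
$$\|h\|_{L^4}\lesssim N^\eps\delta,\qquad\|h-\delta\xi\|_{L^4}\lesssim N^{1/4+4\eps}\delta^2.$$
Hence, by \eqref{binom}, the right-hand side of \eqref{sympl} equals
$$-\frac{W(f+h)-W(f)}{2\delta}+O\big(\Upsilon(f)N^{1/4+4\eps}\delta\big).$$
This is $O(Q_{t-\tau,\psi}(f))$ when $|W(f)|\le1$. When $|W(f)|>1$ the same conclusion follows from the direct bound $O(N^\eps\Upsilon(f))$.

We integrate \eqref{sympl} over $[\tau_j,t]$ and use (ii) and $U_t(t)=P_Nu(t)$. This gives
\begin{equation}\label{dN}
d_N\big(u(t),U_{\tau_j}(t)\big)\lesssim N^{-1/9}
\end{equation}
at the grid points $t\ge\tau_j$. By (iii) and \eqref{crude}, \eqref{dN} extends to all $t\in[\tau_{j-1},T]\cap[0,T]$. If $j\ge1$, then (iv) gives $|U_{\tau_j}|_\flat\le J^{1/10}$ on $[\tau_{j-1},T]$. By (i) and Proposition \ref{key}, $U_{\tau_j}$ is $N^\eps$-stable there. For $\tau\in[\tau_{j-1},\tau_j]$ we have $\|U_\tau(\tau)-U_{\tau_j}(\tau)\|_{L^4}\le2/N$, so Lemma \ref{lpert} yields \eqref{Hj} for $j-1$. The lemma follows from \eqref{Hj} and \eqref{dN} with $j=0$.
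\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
Let $u$ be an admissible solution of \eqref{HWm} on $[0,T]$, with $T$ arbitrary, and assume \eqref{close}. We claim that for some $\gamma=\gamma(T)\in(0,1/10]$, outside an event of probability $O(C_0J^{-2})$,
\begin{equation}\label{long}
|\hat u(t,n)-\widehat{u'}(t,n)|\le N^{-\gamma}\quad\text{for }|n|\le N^\gamma,\ t\le T,\qquad\text{where }u'(t)=\Phi^N_tu(0).
\end{equation}
For $T\le t_0$ this is Lemma \ref{lcomp}. Suppose it is known up to a time $T'$. After discarding the event $|(V_m-V_N)(u(0))|>1$, the process $u'$ is admissible for the cutoff $P_N$, with constant $O(C_0)$. Let $L=\lfloor N^{\gamma/2}\rfloor$. By \eqref{wick}, both $V_m$ and $V_N$ satisfy \eqref{close} with $L$ in place of $N$. So Lemma \ref{lcomp} applies at level $L$ to $u(T'+\cdot)$ and to $u'(T'+\cdot)$. Since $\|P_L(u-u')(T')\|_{L^4}\le3/L$, Lemma \ref{lpert} shows that the two trajectories of $\Phi^L$ stay $O(L^{-1+\eps})$ apart. Thus \eqref{long} holds up to $T'+t_0$, with $\gamma/30$ in place of $\gamma$. This proves the claim.

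By Duhamel's formula and \eqref{wick}, admissible solutions satisfy $\E\sup_{t\le T}\|u(t)\|_{H^{-s/2}}\lesssim C_0$. This controls the frequencies $|n|>N^\gamma$ of $u$ and $u'$. With a smaller $\gamma=\gamma(T,s)$ we obtain
\begin{equation}\label{final}
\PP\Big(\sup_{0\le t\le T}\|u(t)-\Phi^N_tu(0)\|_{H^{-s}}>N^{-\gamma}\Big)\lesssim C_0J^{-2}.
\end{equation}
Negative times are covered by the symmetry $u(t,x)\mapsto\bar u(-t,-x)$.

Let $m_k\to1$. For each fixed large $N$, \eqref{close} holds when $k$ is large, and \eqref{final} applies to $u=\Phi^{m_k}f$ with $f$ of law $\rho_{m_k}$. Since $\rho_{m_k}\to\rho$ in total variation, $\Phi^{m_k}f$ is a Cauchy sequence in $\rho$-probability. Its limit $\Phi f$ satisfies the estimate in c), and so does not depend on the sequence. The same convergence of measures shows that $\Phi_t$ preserves $\rho$.

To pass to the limit in the equation, we write $\NN_N(\Phi^N_tf)-\NN(\Phi_tf)$ as
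$$(\NN_N-\NN_L)(\Phi^N_tf)+\big(\NN_L(\Phi^N_tf)-\NN_L(\Phi_tf)\big)+(\NN_L-\NN)(\Phi_tf).$$
Let $N\to\infty$ and then $L\to\infty$. All three terms tend to zero in probability in $L^1([-T,T];H^{-1})$: the second by continuity of $\NN_L$, the others by invariance of $\rho_N$ and $\rho$. Hence $\Phi_tf$ solves \eqref{HW}. Part b) follows from c) and from \eqref{final} with $m\equiv1$. The group law follows from b), applied to $t\mapsto\Phi_{t+t'}f$.
\end{proof}

\section{A-priori estimates for the truncation error}\label{sest}
In this section $u\in\TN$, and probabilities refer to the law of $P_Nf$ under $\mu$, still denoted by $\mu$. We use two Gaussian inequalities \cite{Le}. The first is the Poincar\'e inequality
$$\operatorname{Var}Q\lesssim\E\sup\big\{|dQ[h]|^2:\ h\in\TN,\ \|h\|_{H^{1/2}}\le1\big\}.$$
The second is the isoperimetric inequality: if $\mu(A)\ge1/2$, then the set of points at $H^{1/2}$ distance at most $r$ from $A$ has measure at least $1-e^{-r^2}$.

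Let $\|f\|_*=|\int f|+\|f\|_{\BMO}$. Recall that $\|f\|_{L^q}+\|P_{>0}f\|_*\lesssim\|f\|_*\lesssim\|f\|_{H^{1/2}}$ for $q<\infty$, and that for $f\in\TN$
\begin{equation}\label{bmo}
\|\partial_xf\|_{L^\infty}\lesssim N\|f\|_*,\qquad|f(x)-f(x')|\lesssim\|f\|_*\log(2+N|x-x'|).
\end{equation}
The mean oscillation of $u$ on a given arc has expectation $O(\sqrt J)$. By \eqref{bmo}, arcs with endpoints in a grid of mesh $N^{-3}$ suffice to control $\|u\|_*$. Isoperimetry and a union bound then give
\begin{equation}\label{tail}
\mu\big(\|u\|_*>r\sqrt J\big)\le N^{-cr^2}\qquad\text{for }r\ge r_0.
\end{equation}
Fix $B$ with $\mu(\|u\|_*>\frac B2\sqrt J)\le N^{-1000}$ and set
$$\mathcal G=\big\{u\in\TN:\ \|u\|_*\le B\sqrt J\big\},\qquad\lambda=\Lambda\sqrt J.$$
Here $\Lambda$ is a large constant, to be chosen in Section \ref{spro}. \emph{Implicit constants do not depend on $\Lambda$}, and $N$ is large depending on $\Lambda$.

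Let $\chi\in C_c^\infty(-1,1)$ be real, even and equal to $1$ near $0$, and let $k$ be the kernel of $\chi(D_x/N)$. From now on
$$y=k*u,\qquad\Psi=\Psi[y].$$
For $u\in\mathcal G$ and $|\kappa|\le4/\lambda$, Lemma \ref{lRH} applies with $p=10^4$ and $\delta\lesssim1/\Lambda$.

Put $d(x,x')=u(x')-y(x)$. Since $\int k(x-x')d(x,x')\,dx'=0$, we have
\begin{equation}\label{dec}
k*(|u|^2u)=|y|^2y+R_0+yR_1+\bar yR_2,
\end{equation}
where $R_0,R_1,R_2$ are the integrals in $x'$ of $|d|^2d$, $2|d|^2$, $d^2$ against $k(x-x')$. Note that $|d(x,x')|\lesssim(1+N|x-x'|)^2\omega_u(x)$, where
$$\omega_u(x)=\sup_{x'}\frac{|\partial_xu(x')|}{N(1+N|x-x'|)}.$$
So $R_0$ is a trilinear expression and $R_1,R_2$ are bilinear expressions, bounded pointwise by the product of the functions $\omega$ of their arguments. By \eqref{bmo} and the Plancherel--P\'olya inequality,
\begin{equation}\label{omega}
\|\omega_h\|_{L^\infty}\lesssim\|h\|_*,\qquad\|\omega_h\|_{L^2}\lesssim N^{-1}\|\partial_xh\|_{L^2}\lesssim N^{-1/2}\|h\|_{H^{1/2}},\qquad h\in\TN.
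\end{equation}

The error in \eqref{dec} is not small, but it averages out once a multiple of $y$ is removed. We set
\begin{gather*}
R=R_0+y(R_1-\nu)+\bar yR_2,\qquad R^*=\bar R_0+\bar y(R_1-\nu)+y\bar R_2,\\
Y=RE+R^*F,\qquad Z=(R_1-\nu)E+\bar R_2F,
\end{gather*}
where the deterministic constant $\nu=\nu(\kappa)$ is defined by $\E[\mathbf 1_{\mathcal G}\int Z_{12}]=0$. On $\mathcal G$ we have $\int E_{12}=1+O(1/\Lambda)$. Hence $\nu$ is well defined and analytic for $|\kappa|<4/\lambda$, and
\begin{equation}\label{Rb}
|\nu|\lesssim J,\qquad|R|+|R^*|\lesssim J(\sqrt J+|y|)\quad\text{for }u\in\mathcal G.
\end{equation}

\begin{lemma}\label{lsym}
The function $\nu$ is real on both coordinate axes. For imaginary $\kappa$ with $|\kappa|\le2/\lambda$, the matrices $\E Y(x)$ and $\E Z(x)$ do not depend on $x$ and are $O(1/N)$.
\end{lemma}
\begin{proof}
The measure $\mu$ and the set $\mathcal G$ are invariant under translations, under $u\mapsto e^{\im\vartheta}u$, and under $u(x)\mapsto\bar u(-x)$. The last symmetry sends $\Psi(\kappa,x)$ to $\overline{\Psi(\bar\kappa,-x)}$, so $\nu(\bar\kappa)=\overline{\nu(\kappa)}$. Also $\Psi(-\kappa)=e_0\Psi(\kappa)e_0$, so $\kappa\mapsto-\kappa$ replaces $E,F$ by $-e_0Ee_0,-e_0Fe_0$. Hence $\nu$ is even, and real on both axes.

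Let $\kappa$ be imaginary. The map $u\mapsto e^{\im\vartheta}u$ conjugates $\Psi$ and $Y$ by $e^{\im\vartheta e_0/2}$. It acts on $Z$ by the same conjugation followed by multiplication by $e^{-\im\vartheta}$. Thus $\E[\mathbf 1_{\mathcal G}Z]$ is a multiple of $e_+$, and it vanishes by the choice of $\nu$. Likewise $H(\kappa)=\E[\mathbf 1_{\mathcal G}Y]$ is diagonal. The two previous symmetries give $\overline{H(\kappa)}=H(-\kappa)=-H(\kappa)$. Since $Y$ is Hermitian, $H=0$. The complement of $\mathcal G$ contributes $O(1/N)$, by \eqref{tail} and $|E|=|F|=1$.
\end{proof}

\begin{lemma}\label{lvar}
For imaginary $\kappa$ with $|\kappa|\le2/\lambda$ and every $\phi\in L^2(\T)$,
$$\E\Big|\int Z\phi\Big|^2\lesssim\frac JN\|\phi\|^2_{L^2},\qquad\E\Big|\int Y\phi\Big|^2\lesssim\frac{J^2}N\|\phi\|_{L^2}^2.$$
\end{lemma}
\begin{proof}
Let $S_Z,S_Y<\infty$ be the suprema of the left-hand sides over $\|\phi\|_{L^2}\le1$. Let $h\in\TN$ with $\|h\|_{H^{1/2}}\le1$, and $\eta=k*h$. Then
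\begin{align*}
dZ[h]&=\big[Z,\Xi[\eta]\big]+O(\omega_h\omega_u),\\
dY[h]&=\big[Y,\Xi[\eta]\big]+\eta Z+\bar\eta Z^\dagger+O\big(\omega_h\omega_u(\omega_u+|y|)\big).
\end{align*}
The matrix $\Xi[\eta]$ has degree at most $N$. By \eqref{XiH} and \eqref{omega},
$$\Big|\int dZ[h]\,\phi\Big|^2\lesssim|\kappa|^2\sum_{|n|\le N}\frac1{\langle n\rangle}\Big|\int Z\phi\,e^{\im nx}\Big|^2+\frac1N\|\omega_u\phi\|_{L^2}^2.$$
The Poincar\'e inequality, Lemma \ref{lsym} and \eqref{tail} give $S_Z\lesssim|\kappa|^2JS_Z+J/N$. In the same way $S_Y\lesssim|\kappa|^2JS_Y+JS_Z+J^2/N$. Since $|\kappa|^2J\le4/\Lambda^2$, the first terms are absorbed when $\Lambda$ is large.
\end{proof}

Let $P_{>0}=\sum_L\Delta_L$, $L=1,2,4,\dots$, be a smooth Littlewood--Paley decomposition. Only $L\le10N$ contribute to $P_{>0}Y$.

\begin{lemma}\label{ldev}
Fix $x\in\T$, $L\le10N$ and an imaginary $\kappa$ with $|\kappa|\le2/\lambda$. Outside a set of measure $N^{-200}$,
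$$|\Delta_LY(x)|\lesssim(L/N)^{1/3}J\big(\sqrt J+|y(x)|\big).$$
\end{lemma}
\begin{proof}
We may take $x=0$. Write $\Delta_LY(0)=\int\zeta^2\phi\,Y$ with $\zeta(x)=(1+L^2\sin^2(x/2))^{-1}$. Then $\|\zeta\|_{H^{1/2}}\lesssim1$, and $\phi$ is a trigonometric polynomial of degree $O(L)$ with $\|\phi\|^2_{L^2}\lesssim L$. We apply Lemma \ref{lvar} to each of the $O(N)$ Fourier coefficients of $\phi Z$, $\phi Z^\dagger$ and $\phi Y$. With \eqref{tail}, we see that the conditions
\begin{gather*}
\|u^0\|_*+|y^0(0)|\lesssim\sqrt J,\qquad\|\phi Y^0\|_{H^{-1/2}}\lesssim J^{3/2}(L/N)^{1/2},\\
\|\phi Z^0\|_{H^{-1/2}}+\|\phi Z^{0\dagger}\|_{H^{-1/2}}\lesssim J(L/N)^{1/2}
\end{gather*}
hold for a set of $u^0$ of measure at least $1/2$. The superscript $0$ marks the objects built from $u^0$. By isoperimetry, outside a set of measure $N^{-200}$ we have $u=u^0+h$ with such a $u^0$ and $\|h\|_{H^{1/2}}\lesssim\sqrt J$.

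Let $\eta=k*h$. By Lemma \ref{lunit} and the multilinear structure of $R$,
$$Y=g^{-1}\big(Y^0+\eta Z^0+\bar\eta Z^{0\dagger}\big)g+O\big(\omega_h\sqrt J(\sqrt J+|y|)\big),$$
where $g$ is unitary and $\|g\|_{H^{1/2}}\lesssim1$. Put $H=(\sqrt J+|y(0)|)\log(2+N/L)$. By \eqref{bmo} and $\eta(0)=y(0)-y^0(0)$, we have $\|\zeta y\|_{L^\infty}+\|\zeta\eta\|_{L^\infty}\lesssim H$. Next,
$$|(\zeta^2\eta)(x)-(\zeta^2\eta)(x')|\le|\eta(x)-\eta(x')|+2\|\zeta\eta\|_{L^\infty}|\zeta(x)-\zeta(x')|,$$
so $\zeta^2\eta$ has norm $O(H)$ in the algebra $H^{1/2}\cap L^\infty$. By duality, the main term contributes $O(JH(L/N)^{1/2})$ to $\int\zeta^2\phi\,Y$. The remainder contributes $O(\sqrt JH\|\phi\|_{L^2}\|\omega_h\|_{L^2})$, which obeys the same bound by \eqref{omega}.
\end{proof}

We now return to a real spectral parameter. Let $\ell=P_{\le0}y$ and $\ell_0=P_{[-M^{10},0]}u$.

\begin{lemma}\label{lgood}
There is a set $\mathcal G'\subset\TN$ with $\mu(\mathcal G')\ge1-N^{-100}$ and the following property. Every $u\in\TN$ at $L^\infty$ distance at most $N^{-15}$ from $\mathcal G'$ belongs to $\mathcal G$ and satisfies, for $\kappa=1/\lambda$,
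\begin{gather}
\big|\Psi(P_{>0}Y)\Psi^{-1}\big|\lesssim J(\sqrt J+|y|)\quad\text{on }\T,\label{G1}\\
\big\|P_{[1,M]}(\bar\ell\ell^j-\bar\ell_0\ell_0^j)\big\|_{L^\infty}\le1,\qquad j=0,1,2.\label{G2}
\end{gather}
\end{lemma}
\begin{proof}
Let $T_L=\Psi(\Delta_LY)\Psi^{-1}$. Since $Y=\Psi^{-1}(Re_++R^*e_-)\Psi$, the estimates \eqref{Psib}, \eqref{Rb} and \eqref{bmo} give, for $u\in\mathcal G$ and complex $|\kappa|<4/\lambda$,
\begin{equation}\label{disc}
\begin{split}
|T_L(x)|&\lesssim\int\frac{L\,(1+N|x-x'|)^{4/p}}{(1+L|x-x'|)^{2}}\,J\big(\sqrt J+|y(x')|\big)\,dx'\\
&\lesssim(N/L)^{1/100}J\big(\sqrt J+|y(x)|\big).
\end{split}
\end{equation}
By the Bernstein and Cauchy inequalities and by \eqref{Xi}, $T_L$ is Lipschitz with constant $N^3$ in $x$, in $|\kappa|\le2/\lambda$, and in $u\in\mathcal G$ for the $L^\infty$ distance.

We require of $u\in\mathcal G'$ that $\|u\|_*\le\frac B2\sqrt J$, and that the conclusion of Lemma \ref{ldev} hold for all $L$ and all $x,\kappa$ in grids of mesh $N^{-10}$. For imaginary $\kappa$ we have $|T_L|=|\Delta_LY|$. Hence, for $u$ near $\mathcal G'$ and all $x$,
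\begin{equation}\label{segm}
|T_L(x)|\lesssim(L/N)^{1/3}J\big(\sqrt J+|y(x)|\big)\qquad\text{for }\kappa\in\im[-2/\lambda,2/\lambda].
\end{equation}
The function $\log|T_L(x)|$ is subharmonic in $\kappa$. In the half-disc $|\kappa|<2/\lambda$, $\operatorname{Re}\kappa>0$, the harmonic measure of the diameter seen from $1/\lambda$ is $1-\frac4\pi\arctan\frac12>\frac13$. So \eqref{disc} and \eqref{segm} give $|T_L|\lesssim(L/N)^{1/10}J(\sqrt J+|y|)$ at $\kappa=1/\lambda$. Summing over $L$ proves \eqref{G1}.

The Wick corrections to $\bar\ell\ell^j$ and $\bar\ell_0\ell_0^j$ have no positive frequencies. Therefore the Fourier coefficients of the difference at $1\le n\le M$ have second moment $O(M^{-10}\log M)$. They are polynomials of degree at most three in the Gaussians, so they are all smaller than $M^{-2}$ outside a set of measure $e^{-M}$. Adding this condition to the definition of $\mathcal G'$ gives \eqref{G2}.
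\end{proof}

\section{Proof of Proposition \ref{key}}\label{spro}
Let $\Sigma_N$ be the set of $f\in\TN$ such that $\Phi_t^Nf$ and its reflection in $x$ belong to $\mathcal G'$ for all $t\in N^{-20}\Z\cap[-1,1]$. By invariance its complement has $\rho_N$-measure $O(N^{-30})$. Let $f\in\Sigma_N$ and $u=\Phi^N_tf$, and suppose that $|u|_\flat\le J^{1/10}$ on an interval $I\subset[-\frac12,\frac12]$. By \eqref{crude}, Lemma \ref{lgood} applies to $u(t)$ and to its reflection for all $t\in I$.

Set $D_\pm=\partial_t\pm\partial_x$, $P_+=P_{[1,N]}$, $P_-=P_{[-N,0]}$, $u_\pm=P_\pm u$ and
$$\Omega=\lambda^2+|u_+|^2+|u_-|^2.$$
The equation reads $\im D_\pm u_\pm=P_\pm((|u|^2-2\sigma_N)u)$, with $\sigma_N\lesssim J$. For each fixed $q<\infty$,
\begin{equation}\label{ub}
\begin{gathered}
\|u_\pm\|_*+\|u-y\|_{L^\infty}\lesssim\sqrt J,\qquad\|u_\pm\|_{L^\infty}+\|D_\pm u_\pm\|_{L^q}\lesssim J^{3/2},\\
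\|D_\pm u_\pm\|_{L^\infty}\lesssim J^6.
\end{gathered}
\end{equation}
Let $\mathcal Ag(x)$ be the average of $g$ over $[x-1/M,x+1/M]$. Then $1-\mathcal A=\partial_x\mathcal B$, where $\mathcal B$ is the convolution with a bounded kernel supported in $[-1/M,1/M]$. Thus
\begin{equation}\label{Bb}
\|\mathcal Bg\|_{L^\infty}\lesssim J^{-50}\|g\|_{L^2}.
\end{equation}
The symbol of $\mathcal A$ is $O(M/|n|)$, so $|\mathcal Au_\pm|\lesssim|u|_\flat+M^{-4}\|u\|_{L^2}\lesssim\sqrt J$. By the John--Nirenberg inequality,
\begin{equation}\label{Au}
\mathcal A|u_\pm|^q\lesssim J^{q/2},\qquad\mathcal A\Omega\lesssim\lambda^2.
\end{equation}

\begin{lemma}\label{lphase}
There is a smooth real function $\beta_1$ on $I\times\T$ such that
$$D_+\beta_1=-|y|^2+O(\lambda\sqrt\Omega),\qquad\|\beta_1\|_{\BMO}\lesssim1/\Lambda,\qquad\|\beta_1\|_{L^\infty}\lesssim J/\Lambda.$$
\end{lemma}
\begin{proof}
Take $\kappa=1/\lambda$, $v=P_{>0}y$ and $\varpi=\nu-2\sigma_N$, which is real and $O(J)$. By \eqref{dec}, $D_+v=P_{>0}(h_0-\im R)$, with $h_0$ as in Lemma \ref{lLax}. The map $v\mapsto\Psi$ commutes with translations, so
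$$\Psi^{-1}D_+\Psi=\Xi[h_0]+\Xi[-\im R].$$
By \eqref{Xi},
$$\Xi[-\im R]=\im\kappa\bar RF-\im\kappa P_{>0}Y+C(t),\qquad|C(t)|\lesssim\kappa\|R\|_{L^2}\lesssim J.$$
Put $\mathcal R=\im\kappa\bar Re_--\im\kappa\Psi(P_{>0}Y)\Psi^{-1}$ and $\mathcal K=\Xi[h_0]-\Psi^{-1}\mathcal M\Psi$. Then
\begin{equation}\label{DPsi}
D_+\Psi=(\mathcal M+\mathcal R)\Psi+\Psi(\mathcal K+C(t)),\qquad|\mathcal R|\lesssim\lambda\sqrt\Omega,
\end{equation}
by \eqref{Rb} and \eqref{G1}.

We turn to $\mathcal K$. Its mean is $O(\lambda^2)$ by \eqref{Psib}. Like $\Psi$ and $\mathcal M$, it has the form $\left(\begin{smallmatrix}z_1&z_2\\ \bar z_2&\bar z_1\end{smallmatrix}\right)$. So the entries of $P_{<0}\mathcal K$ are conjugates of entries of $P_{>0}\mathcal K$, and it suffices to study the latter. Write $G_-=(\Id-\kappa\ell e_+)G$, where $G=(\Id-\kappa ve_+)\Psi$ is antiholomorphic. Lemma \ref{lLax} gives
$$P_{>0}\mathcal K=\sum_{j=0}^2P_{>0}(b_jQ_j),\qquad b_j=\lambda\kappa^j\bar\ell\ell^j,\qquad Q_j=G^{-1}C_jG,$$
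with numerical matrices $C_j$. By \eqref{ub}, \eqref{Psib} and \eqref{Xi}, we have in $L^{2000}$
$$\|b_j\|\lesssim\lambda^2,\qquad\|D_-b_j\|\lesssim\lambda^4,\qquad\|Q_j\|\lesssim1,\qquad\|D_+Q_j\|\lesssim\lambda^2.$$
As $Q_j$ is antiholomorphic, only the positive frequencies of $b_j$ contribute, and multiplication by $Q_j$ does not increase them. By Bernstein's inequality, \eqref{G2} and $\|\ell_0\|_{L^\infty}\le J^{1/10}$,
$$\big\|P_{>0}(Q_jP_{[1,M]}b_j)\big\|_{L^\infty}\lesssim M^{1/1000}\lambda J^{3/10}\le\lambda^2.$$
For $L=M,2M,4M,\dots$ let $r=\partial_x^{-1}P_{(L,2L]}b_j$ and $\mathcal K_L=P_{>0}(Q_j\partial_xr)$. Since $2\partial_x=D_+-D_-$,
$$2\mathcal K_L=D_+P_{>0}(rQ_j)-P_{>0}\big(rD_+Q_j+Q_jD_-r\big).$$
We estimate $\mathcal K_L$ either directly or through this identity. Along any characteristic $x-t=\mathrm{const}$, this gives
$$\Big|\int_{t_1}^{t_2}\mathcal K_L\,dt\Big|\lesssim\lambda^4L^{1/1000}\min\big(|t_2-t_1|,L^{-1}\big)\le\lambda^4L^{-1/8}|t_2-t_1|^{3/4}.$$
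Summing, we obtain $\mathcal K+C(t)=\mathcal K'+\mathcal K''$, where $|\mathcal K'|\lesssim\lambda^2$ and the primitive $X$ of $\mathcal K''$ along each characteristic has H\"older seminorm $[X]_{3/4}\le1/J$.

Let $\Gamma$ solve $D_+\Gamma=-\mathcal K''\Gamma$, with $\Gamma=\Id$ at some time in $I$. Young's inequality \cite{Yo} states that
$$\Big|\int_{t_1}^{t_2}dX\,\big(\Gamma-\Gamma(t_1)\big)\Big|\lesssim[X]_{3/4}[\Gamma]_{3/4}|t_2-t_1|^{3/2}.$$
It gives $[\Gamma]_{3/4}\lesssim J^{-1}(1+[\Gamma]_{3/4})$, hence $\Gamma=\Id+O(1/J)$. By \eqref{DPsi},
$$D_+(\Psi\Gamma)=(\mathcal M+\mathcal R)\Psi\Gamma+\Psi\mathcal K'\Gamma.$$
All entries of $\Psi$ are bounded by $|a|$, by Lemma \ref{lRH}. Therefore $\tilde a=(\Psi\Gamma)_{11}$ satisfies
$$\tilde a=a\,(1+O(1/J)),\qquad D_+\tilde a/\tilde a=-\im|y|^2+O(\lambda\sqrt\Omega).$$
We take $\beta_1=\arg\tilde a=\arg a+O(1/J)$ and conclude by \eqref{arg}.
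\end{proof}

\begin{lemma}\label{lweight}
There are smooth real functions $\beta_\pm$ on $I\times\T$ such that
\begin{gather*}
D_\pm\beta_\pm\le-\Omega+O(\lambda^2),\qquad|D_\pm\beta_\pm|\lesssim\Omega,\\
\|\beta_\pm\|_{\BMO}+\|\mathcal A\beta_\pm\|_{L^\infty}\lesssim1/\Lambda,\qquad\|\beta_\pm\|_{L^\infty}\lesssim J/\Lambda.
\end{gather*}
\end{lemma}
\begin{proof}
Let $\beta_2=-\frac12\mathcal B|u_-|^2$. By \eqref{ub}, \eqref{Bb} and \eqref{Au}, $\beta_2=O(1/J)$ and
$$D_+\beta_2=-(1-\mathcal A)|u_-|^2-\tfrac12\mathcal BD_-|u_-|^2=-|u_-|^2+O(J).$$
Since $\Omega\lesssim\lambda^2+|y|^2+|u_-|^2$, we get $D_+(\beta_1+\beta_2)\le-c\,\Omega+O(\lambda^2)$ with an absolute $c>0$. Set $\beta_+=c^{-1}(1-\mathcal A)(\beta_1+\beta_2)$. The required bounds follow from \eqref{Au} and from $\|\mathcal A(1-\mathcal A)g\|_{L^\infty}\lesssim\|g\|_{\BMO}$.

The function $\beta_-$ comes from the reflected solution $u(t,-x)$. The reflection moves the zero mode, of size $O(\sqrt J)$, to the other component. This changes $\Omega$ by a bounded factor only.
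\end{proof}

We can now estimate a solution $w=w_++w_-$ of the equation \eqref{lin} linearized at $u$. It satisfies $\im D_\pm w_\pm=P_\pm\mathcal Lw$, and $|\mathcal Lg|\lesssim\Omega|g|$ for every $g$. For a constant $K\ge1$ set
$$\theta_\pm=e^{K\beta_\pm},\qquad\mathcal E_\pm=\int\theta_\pm|w_\pm|^4,\qquad\mathcal E=\mathcal E_++\mathcal E_-.$$
We assume that $K/\Lambda$ is small. The John--Nirenberg inequality then gives
\begin{equation}\label{Ath}
\mathcal A(\theta_\pm^{\,q})\lesssim1\qquad\text{for }|q|\le100.
\end{equation}
It also shows that a weight whose logarithm is small in $\BMO$ belongs to the Muckenhoupt class $A_{4/3}$, with an absolute constant. By \cite{HMW}, $P_+$ and $P_-$ are bounded on $L^{4/3}$ with such a weight, again with an absolute constant. This applies to $\theta_\pm^{-1/3}$. It applies to $\Omega\theta_\pm^{-1/3}$ too, because $\log\Omega$ is a Lipschitz function of $(u_+,u_-)$ with constant $1/\lambda$. Hence $z=P_+(\theta_+|w_+|^2w_+)$ satisfies
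\begin{equation}\label{zb}
\int\theta_+^{-1/3}|z|^{4/3}\lesssim\mathcal E_+,\qquad\int\Omega\theta_+^{-1/3}|z|^{4/3}\lesssim\int\Omega\theta_+|w_+|^4.
\end{equation}

We have
$$\frac d{dt}\mathcal E_+=K\int(D_+\beta_+)\theta_+|w_+|^4+4\operatorname{Im}\int\bar z\,\mathcal Lw_++4\operatorname{Im}\int\bar z\,\mathcal Lw_-.$$
By H\"older's inequality and \eqref{zb}, the second term is at most $C\int\Omega\theta_+|w_+|^4$, with $C\geq1$ absolute. We fix $K=C$. Lemma \ref{lweight} gives
\begin{equation}\label{dE}
\frac d{dt}\mathcal E_+\le O(\lambda^2)\,\mathcal E_++4\operatorname{Im}\int\bar z\,\mathcal Lw_-.
\end{equation}

For the last term we use that the two waves travel in opposite directions. The function $\bar z\mathcal Lw_-$ is a linear combination of finitely many products $f_+f_-$, where
$$f_+=p_+\bar z,\qquad f_-=p_-w_-\ \text{ or }\ p_-\bar w_-.$$
Here $p_\pm$ is a monomial in $u_\pm,\bar u_\pm,\sqrt{\sigma_N}$, and the two degrees add up to $2$. We use the identity
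\begin{equation}\label{trans}
\int f_+f_-=\int f_+\mathcal Af_-+\frac12\frac d{dt}\int f_+\mathcal Bf_--\frac12\int\big(D_+f_+\,\mathcal Bf_-+f_+\,\mathcal BD_-f_-\big).
\end{equation}
We write the first term as a double integral and apply H\"older's inequality. By \eqref{zb}, \eqref{Au} and \eqref{Ath},
$$\Big|\int f_+\mathcal Af_-\Big|\lesssim\Big(\mathcal E_+\big\|\mathcal A(\theta_-^{-1/3}|p_-|^{4/3})\big\|_{L^\infty}\Big)^{3/4}\Big(\mathcal E_-\big\|\mathcal A(\theta_+|p_+|^4)\big\|_{L^\infty}\Big)^{1/4}\lesssim J\mathcal E.$$
For the other terms crude bounds suffice. By \eqref{Ath}, $\|w_\pm\|_{L^{7/2}}\lesssim\mathcal E^{1/4}$. Since $\Omega\lesssim J^3$, it follows that $\|D_\pm w_\pm\|_{L^{7/2}}\lesssim J^3\mathcal E^{1/4}$ and $\|z\|_{L^{8/7}}+\|D_+z\|_{L^{8/7}}\lesssim J^3\mathcal E^{3/4}$. With \eqref{ub} we get
$$\|f_+\|_{L^1}+\|D_+f_+\|_{L^1}\lesssim J^{11}\mathcal E^{3/4},\qquad\|f_-\|_{L^2}+\|D_-f_-\|_{L^2}\lesssim J^{11}\mathcal E^{1/4}.$$
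By \eqref{Bb}, each integral containing $\mathcal B$ in \eqref{trans} is $O(\mathcal E/J)$.

The same argument applies to $\mathcal E_-$. Moving the time derivatives in \eqref{trans} to the left of \eqref{dE}, we obtain a quantity $\tilde{\mathcal E}=(1+O(1/J))\mathcal E$ with
$$\frac d{dt}\tilde{\mathcal E}\le C\lambda^2\tilde{\mathcal E}.$$
The weights $e^{-K\beta_\pm}$ give the corresponding estimate backward in time. Since $\|\beta_\pm\|_{L^\infty}\lesssim J/\Lambda$ and $\lambda^2=\Lambda^2J$, Gronwall's lemma yields
$$\|S_u(t,t')\|_{L^4\to L^4}\lesssim N^{C/\Lambda+C\Lambda^2|t-t'|},\qquad t,t'\in I,$$
with $C$ absolute. We choose first $\Lambda$ large and then $t_0$ small, so that the exponent is at most $\eps/2$ when $I\subset[-t_0,t_0]$. As $\|u\|_{L^\infty}\lesssim J^{3/2}$, the trajectory $u$ is $N^\eps$-stable on $I$ for large $N$. This proves Proposition \ref{key}, and with it Theorem \ref{main}. \qed

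\begin{thebibliography}{99}
\bibitem{AAK} V. M. Adamyan, D. Z. Arov, M. G. Krein, \emph{Infinite Hankel matrices and generalized Carath\'eodory--Fej\'er and I. Schur problems}, Funct. Anal. Appl. 2 (1968).
\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
\bibitem{AF} L. Ambrosio, A. Figalli, \emph{On flows associated to Sobolev vector fields in Wiener spaces: an approach \`a la DiPerna--Lions}, J. Funct. Anal. 256 (2009).
\bibitem{AS} Z. Ammari, V. Sohinger, \emph{Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs}, arXiv:2102.12202.
\bibitem{B} J. Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).
\bibitem{BB} J. Bourgain, A. Bulut, \emph{Almost sure global well-posedness for the radial nonlinear Schr\"odinger equation on the unit ball II: the 3d case}, J. Eur. Math. Soc. 16 (2014).
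\bibitem{BTT} N. Burq, L. Thomann, N. Tzvetkov, \emph{Remarks on the Gibbs measures for nonlinear dispersive equations}, Ann. Fac. Sci. Toulouse Math. 27 (2018); arXiv:1412.7499.
\bibitem{CP} A. Choffrut, O. Pocovnicu, \emph{Ill-posedness of the cubic nonlinear half-wave equation and other fractional NLS on the real line}, arXiv:1601.02000.
\bibitem{CRW} R. Coifman, R. Rochberg, G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).
\bibitem{De} Y. Deng, \emph{Invariance of the Gibbs measure for the Benjamin--Ono equation}, J. Eur. Math. Soc. 17 (2015).
\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, \emph{Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024).
\bibitem{DL} R. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
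\bibitem{Ga} J. Garnett, \emph{Bounded analytic functions}, Graduate Texts in Mathematics 236, Springer, 2007.
\bibitem{GTV} V. Georgiev, N. Tzvetkov, N. Visciglia, \emph{On the regularity of the flow map associated with the 1D cubic periodic Half-Wave equation}, arXiv:1508.03496.
\bibitem{GG1} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem{GG2} P. G\'erard, S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012).
\bibitem{GK} P. G\'erard, H. Koch, \emph{The cubic Szeg\H{o} flow at low regularity}, S\'eminaire Laurent Schwartz (2016--2017).
\bibitem{GP} P. G\'erard, A. Pushnitski, \emph{Unbounded Hankel operators and the flow of the cubic Szeg\H{o} equation}, arXiv:2206.11543.
\bibitem{HMW} R. Hunt, B. Muckenhoupt, R. Wheeden, \emph{Weighted norm inequalities for the conjugate function and Hilbert transform}, Trans. Amer. Math. Soc. 176 (1973).
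\bibitem{Le} M. Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., 2001.
\bibitem{LW} R. Liang, Y. Wang, \emph{Gibbs dynamics for fractional nonlinear Schr\"odinger equations with weak dispersion}, arXiv:2306.07645.
\bibitem{Oh} T. Oh, \emph{Remarks on nonlinear smoothing under randomization for the periodic KdV and the cubic Szeg\H{o} equation}, Funkcial. Ekvac. 54 (2011).
\bibitem{Si} B. Simon, \emph{The $P(\phi)_2$ Euclidean (quantum) field theory}, Princeton Univ. Press, 1974.
\bibitem{ST1} C. Sun, N. Tzvetkov, \emph{Gibbs measure dynamics for the fractional NLS}, arXiv:1912.07303.
\bibitem{ST2} C. Sun, N. Tzvetkov, \emph{Refined probabilistic global well-posedness for the weakly dispersive NLS}, arXiv:2010.13065.
\bibitem{TT} T. Tao, C. Thiele, \emph{Nonlinear Fourier analysis}, arXiv:1201.5129.
\bibitem{WYZZ} Y. Wang, H. Yue, C. Zhang, L. Zhao, \emph{Invariant Gibbs measures and global dynamics for fractional cubic Schr\"odinger equations on the torus}, arXiv:2606.30223.
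\bibitem{Yo} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).
\end{thebibliography}
\end{document}
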